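\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate,hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\allowdisplaybreaks[2]
\numberwithin{equation}{section}
\newcommand{\ex}{\mathbb{E}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Asymptotic formulas for the pseudomoments of Euler products}
\author{Claude}
\date{Autonomous unpublished manuscript}

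\begin{abstract}
We obtain an asymptotic formula for the $2q$-th pseudomoment of $\zeta(s)^{\beta}$ for every $q>0$ and every $\beta>0$, including all exponents at and below the phase transition. The result holds for a general class of Euler products, and we identify the arithmetic factor in each range. We also remove the losses in $q$ from the uniform bound of Gerspach and Lamzouri.
\end{abstract}

\maketitle

\section{Introduction}

The pseudomoments of a Dirichlet series are the moments of its partial sums on the critical line. If the coefficients are $g(n)$, they are given for $q>0$ by
\[
\Psi_{2q,g}(x):=\lim_{T\to\infty}\frac1T\int_T^{2T}\Big|\sum_{n\le x}\frac{g(n)}{n^{1/2+it}}\Big|^{2q}dt .
\]
Throughout the paper we write $L=\log x$ and $N=\log\log x$. Conrey and Gamburd \cite{CG} introduced these quantities for the Riemann zeta function, and showed that $\Psi_{2q,1}(x)\sim C_qL^{q^2}$ when $q$ is an integer.

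For real $q$, much attention has gone to the coefficients $d_\beta$ of $\zeta(s)^\beta$. Bondarenko, Heap and Seip \cite{BHS} proved that $\Psi_{2q,d_\beta}(x)\asymp L^{q^2\beta^2}$ for $q>1/2$. Bondarenko, Brevig, Saksman, Seip and Zhao \cite{BBSSZ} found that this fails if $\beta>1$ and $q$ is small. By work of Gerspach \cite{Ge} for $\beta\ge1$, and of Gerspach and Lamzouri \cite{GL} for $\beta<1$, it holds as soon as $q$ exceeds the critical exponent
\[
q_c=q_c(\beta):=\begin{cases}0&\text{if }0<\beta\le1,\\ 2(\beta-1)/\beta^2&\text{if }1<\beta<2,\\ 1/2&\text{if }\beta\ge2.\end{cases}
\]
For $q\le q_c$, Gerspach \cite{Ge} determined the size of $\Psi_{2q,d_\beta}(x)$ up to powers of $N$. Recently Hamdan \cite{Ham} proved the upper bound $\Psi_{2q,d_\beta}(x)\ll L^{2q(\beta-1)}N^{-3q\beta/2}$ for $1<\beta<2$ and $q<q_c$, which is the order conjectured by Gerspach.

In this paper we replace all of these estimates by asymptotic formulas. Define
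\[
\Upsilon=\Upsilon_{q,\beta}(x):=\begin{cases}
L^{q^2\beta^2}&\text{if }q>q_c,\\[2pt]
L^{q^2\beta^2}N^{3/\beta-2}&\text{if }q=q_c\text{ and }1<\beta<3/2,\\
L^{q^2\beta^2}\log N&\text{if }q=q_c\text{ and }\beta=3/2,\\
L^{q^2\beta^2}&\text{if }q=q_c\text{ and }3/2<\beta<2,\\
L^{q^2\beta^2}N^{1/2}&\text{if }q=q_c\text{ and }\beta=2,\\
L^{q^2\beta^2}N&\text{if }q=q_c\text{ and }\beta>2,\\[2pt]
L^{2q(\beta-1)}N^{-3q\beta/2}&\text{if }q<q_c\text{ and }1<\beta<2,\\
L^{2q}N^{-q}&\text{if }q<q_c\text{ and }\beta=2,\\
L^{q\beta^2/2}&\text{if }q<q_c\text{ and }\beta>2.
\end{cases}
\]
The following is a special case of our main result.

\begin{corollary}\label{zeta}
For all $q>0$ and $\beta>0$ there is a constant $C(q,\beta)>0$ such that
\[
\Psi_{2q,d_\beta}(x)\sim C(q,\beta)\,\Upsilon_{q,\beta}(x)\qquad(x\to\infty).
\]
\end{corollary}

We work with the Euler products considered in \cite{GL}. Thus $g$ is multiplicative,
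\begin{equation}\label{size}
|g(n)|\le\min(An^\theta,B^{\Omega(n)})
\end{equation}
for some $A,B>0$ and $0<\theta<1/48$, and for some $\alpha>0$
\begin{equation}\label{M0}
\lambda_g(x):=\sum_{p\le x}\frac{|g(p)|^2}{p}=\alpha\log\log x+O(1).
\end{equation}
The main theorem of \cite{GL} states that if $\alpha<1$, then uniformly for $0<q\le1/2$
\begin{equation}\label{GLbound}
\Psi_{2q,g}(x)\ll L^{q^2\alpha}\min\{q^{-1},N\}\min\{q^{-3},(\log N)^2\}.
\end{equation}
For asymptotic formulas we use one of the following two forms of \eqref{M0}, in which $c_g$ and $0<\delta<1$ are constants:
\begin{align}
\lambda_g(x)&=\alpha\log\log x+c_g+o(1),\label{M1}\\
\lambda_g(x)&=\alpha\log\log x+c_g+O\big(\exp(-(\log x)^\delta)\big).\label{M2}
\end{align}
By the prime number theorem, $d_z$ satisfies \eqref{M2} with $\alpha=|z|^2$ for every complex $z\neq0$.

Let $X$ be a Steinhaus random multiplicative function. This means that $X$ is completely multiplicative and the $X(p)$ are independent and uniform on the unit circle. Put
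\begin{gather*}
E_p(t):=\sum_{j\ge0}\frac{g(p^j)X(p)^j}{p^{j(1/2+it)}},\qquad F_k(t):=\prod_{\log p\le e^k}E_p(t),\\
a_q(g):=\prod_p\Big(1-\frac1p\Big)^{q^2\alpha}\,\ex|E_p(0)|^{2q}.
\end{gather*}
The last product is the arithmetic factor familiar from the moment conjectures for $L$-functions.

\begin{theorem}\label{Main}
For all $q,\alpha>0$ there is a constant $\gamma(q,\alpha)>0$ with the following property. Let $g$ be a multiplicative function satisfying \eqref{size}, and put $\beta=\sqrt\alpha$.
\begin{enumerate}[\upshape(i)]
\item If $q>q_c$ and \eqref{M1} holds, then $\Psi_{2q,g}(x)\sim\gamma(q,\alpha)a_q(g)(\log x)^{q^2\alpha}$.
\item If $q=q_c$ and \eqref{M2} holds, then $\Psi_{2q,g}(x)\sim\gamma(q,\alpha)a_q(g)\Upsilon_{q,\beta}(x)$.
\item If $q<q_c$ and \eqref{M2} holds, then $\Psi_{2q,g}(x)\sim\gamma(q,\alpha)b_q(g)\Upsilon_{q,\beta}(x)$, where
\[
b_q(g):=\begin{cases}\ex\big(\int_{\mathbb R}|t|^{-2/\beta}\,d\nu_g(t)\big)^{q\beta}&\text{if }1<\beta<2,\\ a_{1/2}(g)^{2q}&\text{if }\beta\ge2\end{cases}
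\]
is positive and finite. Here $\nu_g$ is the vague limit in probability, as the integer $k$ tends to infinity, of the measures
$\big(2k-\frac2\beta\log|F_k(t)|\big)_+|F_k(t)|^{2/\beta}e^{-k}\,dt$.
\end{enumerate}
In case \textup{(iii)} there is moreover a constant $C_\alpha>0$ such that
\begin{equation}\label{gammaform}
\gamma(q,\alpha)=C_\alpha^{\,q}\,\frac{\Gamma(1+q)\,\Gamma(1-q\min(\beta,2))}{\Gamma(1-q)} .
\end{equation}
\end{theorem}

Part (i) contains the range of \cite{GL}, but most of the work lies in parts (ii) and (iii). Note that for $\beta\ge2$ the arithmetic factor freezes at $q=1/2$, just as the exponent of $\log x$ does. The constants $\gamma(q,\alpha)$ and $C_\alpha$ arise as limits, and we do not evaluate them in closed form.

Gerspach and Lamzouri left open whether the dependence on $q$ in \eqref{GLbound} is close to optimal. Under their hypotheses we show that both minima can be removed, and that the resulting estimate survives taking $q$-th roots.

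\begin{theorem}\label{Uniform}
Let $g$ be a multiplicative function satisfying \eqref{size} and \eqref{M0} with $0<\alpha<1$. Then, uniformly for large $x$ and $0<q\le1/2$,
\[
\Psi_{2q,g}(x)=(\log x)^{q^2\alpha}\,e^{O(q)} .
\]
\end{theorem}

Our starting point is to write the partial sum as an integral of $F_N(t)x^{it}/t$. When $q>q_c$ only $|t|\ll1/L$ matters. When $q<q_c$ the integral is dominated by a few peaks of $|F_N|$, located at $|t|\asymp1$ if $\beta<2$ and at $|t|=L^{\alpha/4-1+o(1)}$ if $\beta\ge2$, as the heuristics in \cite{Ge} predict. At $q=q_c$ many scales contribute. The key to (ii) and (iii) is Proposition \ref{OnePeak}, which evaluates the effect of a single peak with a small relative error.

Several ideas come from earlier work. The decomposition by the largest prime factor is Harper's \cite{Har}, and the Gaussian coupling follows Saksman and Webb \cite{SW}. Barriers, and conditioning on a coarse field, are standard in the study of maxima of log-correlated fields \cite{Ai,BDZ}. The measure $\nu_g$ is a critical multiplicative chaos in the derivative normalisation of \cite{DRSV}. Related stable limits are known for supercritical Gaussian chaos \cite{MRV,BH} and for Fourier coefficients of critical chaos \cite{CCFG}, and the limit law of $\sum_{n\le x}X(n)$ was found in \cite{GW}. We use none of these limit theorems.

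\section{Preliminary results}

From now on $g$ satisfies \eqref{size} and \eqref{M0}, and $\beta=\sqrt\alpha$. Implied constants may depend on $g$, and $c,C$ denote positive constants that may change from line to line. We write $\gamma_0$ for Euler's constant.

The factors $E_p$ are holomorphic for $|\im t|\le1/4$, and their joint law is invariant under real translations. Fix an integer $k_0\ge3$ such that $|E_p-1|\le1/2$ in this strip whenever $\log p>e^{k_0}$. Let $F_{j,k}$ be the product of the $E_p$ with $\max(e^j,e^{k_0})<\log p\le e^k$, and let $F_k^*=F_{0,k}$. Then $F_k=F_{k_0}F_k^*$ for $k\ge k_0$, the factor $F_{k_0}$ is bounded, and $F_k^*$ has no zeros.

Let $W$ be a complex Brownian motion with $\ex|W(u)|^2=u$, and put
\[
G_{j,k}(t):=\int_{e^j}^{e^k}e^{-iut}\frac{dW(u)}{\sqrt u}.
\]
These fields are stationary, and $(G_{j+a,k+a}(e^{-a}t))_{j,k,t}$ has the same law for every $a$.

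\begin{lemma}\label{Tilt}
Let $s$ lie in a bounded set of reals, and let $\pr_s$ be the probability measure with density proportional to $|F_k^*(0)|^s$.
\begin{enumerate}[\upshape(a)]
\item For $0\le j\le k$ we have $\ex|F_{j,k}(0)|^s=\exp(\alpha s^2(k-j)/4+O(|s|))$.
\item Under $\pr_s$, the supremum of $|\log F_k^*(e^{-k}z)-\log F_k^*(0)|$ over $|z|\le C$, $|\im z|\le1$ has bounded exponential moments of every fixed order.
\item For $T,u\ge1$, the probability that $|\log F_k^*|+e^{-k}|(\log F_k^*)'|$ exceeds $u$ somewhere on $[-T,T]$ is $\ll Te^k\exp(-cu^2/k)$.
\item Assume \eqref{M1} and let $k\to\infty$. Then $\ex|F_k(0)|^{2q}\sim a_q(g)e^{q^2\alpha(k+\gamma_0)}$. Under $\pr_s$, the function $F_k^*(e^{-k}z)/F_k^*(0)$ converges in law, locally uniformly for $|\im z|<1$, to
\[
\mathbf F_s(z):=\exp\Big(\beta\int_0^1(e^{-iuz}-1)\frac{dW(u)}{\sqrt u}+\frac{\alpha s}2\int_0^1(e^{-iuz}-1)\frac{du}u\Big).
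\]
\end{enumerate}
\end{lemma}

\begin{proof}
The variable $\log E_p(0)$ is centred and equals $g(p)X(p)p^{-1/2}+O(1/p)$. Hence $\log\ex|E_p(0)|^s=s^2|g(p)|^2/(4p)+O(|s|p^{-3/2})$. This gives (a) and, by Mertens' theorem, the first claim in (d).

Under $\pr_s$ the $X(p)$ remain independent, with
\[
\ex_s[g(p)X(p)]=\tfrac s2|g(p)|^2p^{-1/2}+O(1/p),\qquad \ex_s[X(p)^2]\ll1/p.
\]
For bounded $z$ with $|\im z|\le2$, the variable $\log E_p(e^{-k}z)-\log E_p(0)$ is $O(e^{-k}p^{-1/2}\log p)$ and has mean $O(e^{-k}p^{-1}\log p)$. Hoeffding's inequality gives (b) at each point, and the sub-mean value inequality gives it for the supremum. The same argument applied to $\log F_k^*$, on $O(Te^k)$ discs of radius $e^{-k}$, gives (c).

Finally, \eqref{M1} implies that $\sum_{\log p\le e^k}|g(p)|^2p^{-1}\phi(e^{-k}\log p)\to\alpha\int_0^1\phi(u)\,du/u$ for smooth $\phi$ with $\phi(0)=0$. So the last claim follows from Lindeberg's central limit theorem, with tightness supplied by (b).
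\end{proof}

Part (a) of the next lemma is a form of Kahane's comparison principle \cite{Ka}.

\begin{lemma}\label{Compare}
Let $\nu_1,\nu_2$ be finite non-zero measures on a compact set, let $s_1,s_2$ be bounded reals, and put $\Phi(Z)=(\int e^Zd\nu_1)^{s_1}(\int e^Zd\nu_2)^{s_2}$.
\begin{enumerate}[\upshape(a)]
\item If $Z,Z'$ are continuous centred Gaussian fields whose covariances differ by at most $K$, then $\ex\Phi(Z)\le e^{CK}\ex\Phi(Z')$.
\item Let $Z(v)=2\log|F_{j,k}(t(v))|$, where $t(\cdot)$ is continuous and $|\im t(v)|\le e^{-k}$. Then $\ex\Phi(Z)\asymp\ex\Phi(Z')$, where $Z'(v)=2\re\sum_pg(p)\mathcal N_pp^{-1/2-it(v)}$, the sum is over the same primes, and the $\mathcal N_p$ are independent standard complex Gaussians.
\end{enumerate}
The constants do not depend on $\nu_1,\nu_2$.
\end{lemma}

\begin{proof}
For $l\le3$, the $l$-th derivative of $\Phi$ at $Z$ is a signed measure of total variation $O(\Phi(Z))$. By Gaussian integration by parts, the logarithmic derivative in $u$ of $\ex\Phi(\sqrt uZ+\sqrt{1-u}Z')$ is $O(K)$, where $Z,Z'$ are taken independent. This proves (a).

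For (b), exchange the primes one at a time. The two summands $h$ attached to $p$ are centred, their covariances agree up to $O(p^{-3/2})$, and $\ex\|h\|_\infty^3e^{C\|h\|_\infty}\ll p^{-3/2}$. Also $\Phi(Z+h)=\Phi(Z)e^{O(\|h\|_\infty)}$. By Taylor's formula, each exchange multiplies the expectation by $\exp(O(p^{-3/2}))$.
\end{proof}

The covariance of the field $Z'$ in (b) changes by $O(1)$ if the points $t(v)$ are moved by $O(e^{-k})$. Under \eqref{M2} we also have, for real $t$ and $0\le j\le k$,
\begin{equation}\label{cov}
\sum_{e^j<\log p\le e^k}\frac{|g(p)|^2\cos(t\log p)}p=\alpha\int_{e^j}^{e^k}\cos(tu)\frac{du}u+O(\log\log(|t|+3)).
\end{equation}
To see this, use partial summation for $\log p>(2\log(|t|+3))^{1/\delta}$ and the trivial bound for the other primes.

\begin{lemma}\label{LLN}
If $k\to\infty$ and $T\ge e^{k^2}$, then $\frac1T\int_0^T|F_k(t)|\,dt\big/\ex|F_k(0)|\to1$ in $L^2$.
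\end{lemma}

\begin{proof}
The mean is $1$. The second moment is $\frac1T\int_{-T}^T(1-|t|/T)\prod_{\log p\le e^k}\rho_p(t)\,dt$, where $\rho_p(t)=\ex|E_p(t)E_p(0)|/(\ex|E_p(0)|)^2$. Each $\rho_p$ is a continuous function of $p^{it}$ with mean $1$ on the unit circle, and $\log\rho_p(t)=|g(p)|^2\cos(t\log p)/(2p)+O(p^{-3/2})$ for large $p$.

By the mean value theorem $\int_0^T|\sum a_nn^{-it}|^2dt=\sum|a_n|^2(T+O(n))$ of \cite{MV}, the sum of $\log\rho_p$ over $w<p\le\exp(e^k)$ has mean square $O(1/w+k/T)$ on $[-T,T]$. So the product is $O((\log w)^C)$ outside a set of relative measure $O(1/w+k/T)$. As it is always $O(e^{Ck})$, it has bounded mean square. We may therefore restrict it to $p\le w$, with an error that is small when $w$ is large. The Kronecker--Weyl theorem now shows that the second moment tends to $1$.
\end{proof}

\begin{lemma}\label{Couple}
Assume \eqref{M2}. One can define $X$ and $W$ on a common probability space so that, for all real $k\ge j\ge k_0$ and $T\ge1$,
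\[
\ex\sup_{|t|\le T}|\log F_{j,k}(t)-\beta G_{j,k}(t)|\ll T^2\exp(-ce^{\delta j}).
\]
Moreover $F_{k_0}$ is independent of $W$. For each integer $k\ge k_0$, the increments of $W$ after time $e^k$ are independent of $\cF_k:=\sigma(X(p),W(u):\log p\le e^k,\ u\le e^k)$.
\end{lemma}

\begin{proof}
Divide $(e^{k_0},\infty)$ into intervals $I$, of length $\asymp\exp(-u^\delta/4)$ near $u$, so that $e^k$ is an endpoint for every integer $k\ge k_0$. Lindeberg's method, applied to smoothed Lipschitz functions, shows that $\sum_{\log p\in I}g(p)X(p)p^{-1/2}$ is within $L^1$-Wasserstein distance $O((\sum p^{-3/2})^{1/3})=O(e^{-u/6})$ of a complex Gaussian of the same variance. By \eqref{M2}, it can thus be coupled with $\beta\int_Iu^{-1/2}dW(u)$ with mean error $O(\exp(-u^\delta/2))$. Do this independently for the different $I$. The errors for the intervals beyond $e^j$ add up to $O(\exp(-ce^{\delta j}))$.

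Three kinds of error remain. They come from replacing $e^{-iut}$ by its value at an endpoint of each $I$, from the two incomplete intervals at the ends, and from the terms $\log E_p(t)-g(p)X(p)p^{-1/2-it}$. Each is a sum $D(t)$ of independent centred terms, with $\ex(|D(t)|^2+|D'(t)|^2)\ll T^2\exp(-ce^{\delta j})$ for $|t|\le T$. Since $\sup|D|^2\ll\int_{-T}^T(|D|^2+|D'|^2)$, the lemma follows.
\end{proof}

Lastly we need a ballot estimate of a well-known type. We prove it because uniformity is important here.

\begin{lemma}\label{Ballot}
Let $\mathcal B$ be a Brownian bridge from $a\ge0$ to $b\ge0$ on $[0,s]$, and let $0=s_0<\dots<s_n=s$ have gaps in $[1,8]$. Fix $K\ge1$, put $f(t)=K(1+\min(t,s-t))^{1/10}$, and let $P^\pm$ be the probability that $\mathcal B(s_j)\ge\pm f(s_j)$ for all $j$. Then $P^-\ll_K(1+a)(1+b)/s$. Moreover $P^\pm\sim1-e^{-2ab/s}$ as $\min(a,b)\to\infty$, uniformly in the other parameters.
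\end{lemma}

\begin{proof}
The first claim follows from the second on increasing $a$ and $b$ by a constant. Put $a_0=\min(a,b)\ge4K$ and $P=1-e^{-2ab/s}=\pr(\min\mathcal B>0)$. The variable $\mathcal B(t)$ has variance $v=t(s-t)/s$, and its mean $M$ satisfies $M\ge a_0$ and $M^2\ge4abv/s$. The supremum $\phi(t)$ of its density on $[-f(t),f(t)]$ is $\ll_Kv^{-1/2}e^{-M^2/8v}$. Therefore
\[
\epsilon(t):=f(t)^3\frac{ab}{t(s-t)}\phi(t)\ll_KPf(t)^3v^{-3/2}e^{-a_0^2/16v},
\]
and both $\int_0^s\epsilon(t)\,dt$ and $\sum_{0<j<n}\epsilon(s_j)$ are $O_K(Pa_0^{-2/5})$.

Conditioning on $\mathcal B(t)$ gives $\pr(\min\mathcal B>0,\ \mathcal B(t)\le f(t))\ll\epsilon(t)$. Hence $P^+\ge(1-o(1))P$. Next, the joint density of the location and the value of the minimum at $(t,-h)$ is $2(a+h)(b+h)/(t(s-t))$ times the density of $\mathcal B(t)$ at $-h$ (see \cite[Section 2.8]{KS}). Hence
\[
\pr(\mathcal B\ge-f\text{ on }[0,s])\le P+O\Big(\int_0^s\epsilon(t)\,dt\Big)=(1+o(1))P.
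\]
The deviations of $\mathcal B$ from its linear interpolation at the $s_j$ are bridges independent of the values $\mathcal B(s_j)$. With probability at least $1-\eta$ they are everywhere at most $C_\eta f$. Applying the last display with a larger $K$, we get $(1-\eta)P^-\le(1+o(1))P$ for each $\eta>0$.
\end{proof}

\section{From pseudomoments to oscillatory Euler product integrals}

By the Bohr correspondence (see \cite[Section 2]{BHS}),
\[
\Psi_{2q,g}(x)=\ex|S|^{2q},\qquad S:=\sum_{n\le x}\frac{g(n)X(n)}{\sqrt n}.
\]
For integers $l\ge1$, orthogonality and the Cauchy--Schwarz inequality give
\begin{equation}\label{hyper}
\Big(\ex\Big|\sum_nc_nX(n)\Big|^{2l}\Big)^{1/l}\le\sum_nd_l(n)|c_n|^2 .
\end{equation}
Fix an even smooth function $\chi$, supported on $[-1,1]$ and equal to $1$ on $[-1/2,1/2]$. For $M\ge0$ put
\[
S_M:=\frac12F_N(0)+\frac1{2\pi i}\,\mathrm{p.v.}\!\int F_N(t)x^{it}\chi(e^{-M}Lt)\frac{dt}t .
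\]
Let $M_1=\lceil C_1N\rceil$ with $C_1$ large, and $T=e^{M_1}/L$. In $S_{M_1}$, each $x$-smooth $n$ has the weight $\one_{n\le x}+O((1+T|\log(x/n)|)^{-10})$. By \eqref{hyper} and Cauchy--Schwarz, $\|S-S_{M_1}\|_{2l}^4$ is
\[
\ll\sum_{p\mid n\Rightarrow p\le x}\frac{d_l(n)^2|g(n)|^4}n\sum_n\frac{(1+T|\log(x/n)|)^{-40}}n\ll\frac{L^C}T .
\]
So if $C_1$ is large in terms of $g$ and $l$, then
\begin{equation}\label{Perron}
\|S-S_{M_1}\|_{2l}\ll1/L .
\end{equation}

\begin{lemma}\label{Cond}
Fix $l$ and $r$. Let $N/2\le k\le N$ and $|\im z|\le e^{-k}$, and let $h\in L^2$ be supported on $[-T,T]$. Then
\[
\Big\|\int h(t)\big(F_{k,k+r}(t+z)-1\big)dt\Big\|_{2l}^2\ll e^{-k}\int|h|^2 .
\]
\end{lemma}

\begin{proof}
By \eqref{hyper} the left-hand side is at most $\sum C^{\Omega(n)}n^{-1}|\widehat h(\log n)|^2$, summed over the $n>1$ composed of primes with $e^k<\log p\le e^{k+r}$. The weights $C^{\Omega(n)}/n$ have bounded sum. Write $n=pn'$ and apply the Brun--Titchmarsh inequality to $p$. This shows that the $n$ with $\log n$ in an interval $I$ of length $1/T$ have total weight $O(e^{-k}/T)$. Summing over a partition of $\mathbb R$ into such intervals, it remains to note that $\sum_I\sup_I|\widehat h|^2\ll T\|\widehat h\|_2^2+T^{-1}\|\widehat h'\|_2^2\ll T\|h\|_2^2$.
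\end{proof}

For $0\le M<M'\le M_1$ and $U\subset\mathbb R$ we define
\begin{gather*}
\Delta_k^{M,M'}:=\frac1{2\pi i}\int F_k(t)x^{it}\big(\chi(e^{-M'}Lt)-\chi(e^{-M}Lt)\big)\frac{dt}t,\\
V(U):=\Big(\frac1L\int_U|F_N^*(t)|^2\frac{dt}{t^2}\Big)^{1/2}.
\end{gather*}
In particular $S_{M'}-S_M=\Delta_N^{M,M'}$.

\begin{proposition}\label{Reduce}
Suppose that $M'\ll M+1$, and put $U=\{e^{M-1}\le L|t|\le e^{M'}\}$. Then
\[
\ex\,|\Delta_{N-r}^{M,M'}|^s|F_N^*(0)|^b\ll e^{-r}\,\ex\,V(U)^s|F_N^*(0)|^b,
\]
uniformly for integers $0\le r\le\min(M,N/2)$, for $|b|\le1$, and for $s$ in compact subsets of $(0,\infty)$.
\end{proposition}

\begin{proof}
Let $J=\lfloor\min(M,N/2)\rfloor$, so that $M'\ll J+1$. Write
\[
F_{N-r}=F_{N-J}+\sum_{r<j\le J}H_j,\qquad H_j=F_{N-j}(F_{N-j,N-j+1}-1).
\]
The weight $w(t)=(\chi(e^{-M'}Lt)-\chi(e^{-M}Lt))/t$ satisfies $w^{(a)}(t)\ll_a(Le^{-j})^a/|t|$ for $j\le J$. Integrate by parts $D$ times against $x^{it}$, and express the derivatives of $H_j$ by Cauchy's formula on circles of radius $e^j/L$. This gives
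\[
\int H_j(t)x^{it}w(t)\,dt=e^{-Dj}\int_0^1\!\!\int_UH_j\big(t+e^{j+2\pi i\vartheta}/L\big)w_j(t,\vartheta)\,dt\,d\vartheta
\]
with a deterministic $w_j\ll_D1/|t|$. Now condition on the primes with $\log p\le e^{N-j}$. Remove $|F_{N-j,N}(0)|^b$ by Cauchy--Schwarz, at the cost of a factor $e^{O(j)}$, and apply Minkowski's inequality and Lemma \ref{Cond}. The weighted $s$-th moment of the last display is then
\[
\ll e^{(C-Ds)j}\,\ex\Big(\frac1L\int_0^1\!\!\int_U\big|F_{N-j}^*\big(t+e^{j+2\pi i\vartheta}/L\big)\big|^2\frac{dt}{t^2}\,d\vartheta\Big)^{s/2}|F_{N-j}^*(0)|^b .
\]
Removing the shifts and replacing $N-j$ by $N$ changes the relevant covariances by $O(j+1)$. By Lemma \ref{Compare} this costs another factor $e^{O(j+1)}$.

The term $F_{N-J}$ is treated in the same way, with Cauchy--Schwarz in $t$ in place of Lemma \ref{Cond}. This loses a factor $O(e^{sM'/2})=e^{O(J+1)}$. Taking $D$ large and summing over $j$ completes the proof.
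\end{proof}

\section{Above the critical exponent: Proof of Theorems \ref{Main}(i) and \ref{Uniform}}\label{SecAbove}

For $m\ge1$ let $U_m=\{e^{m-2}\le L|t|\le e^m\}$, $V_m=V(U_m)$ and $m_*=\min(m,N)$. Define $V_m^\sharp$ like $V_m$, but with $F_{N-m_*,N}$ in place of $F_N^*$. Then
\begin{equation}\label{factor}
V_m\le V_m^\sharp\sup_{U_m}|F^*_{N-m_*}|.
\end{equation}
The two factors are independent, and the second is controlled by Lemma \ref{Tilt}(a),(b). Cut $U_m$ into $O(e^m)$ intervals of length $1/L$. The same lemma, with subadditivity if $s'\le2$ and Minkowski's inequality if $s'>2$, gives
\begin{equation}\label{sharp}
\big(\ex(V_m^\sharp)^{s'}\big)^{1/s'}\ll\exp\Big(\frac{\alpha s'}4m_*-m+\frac m{\min(s',2)}\Big).
\end{equation}
Hence, for $0<s\le s'$,
\begin{equation}\label{basic}
\ex V_m^s\ll L^{\alpha s^2/4}\exp\Big(\frac{\alpha s(s'-s)}4m_*-sm+\frac{sm}{\min(s',2)}\Big).
\end{equation}

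\begin{proof}[Proof of Theorem \ref{Main}\textup{(i)}]
Let $s=2q>2q_c$. In \eqref{basic} take $s'=s$ if $s>1$, and $s'=\min(2,2/\beta)$ otherwise. In each case $\ex V_m^s\ll L^{q^2\alpha}e^{-cm}$. Apply Proposition \ref{Reduce} to each $\Delta_N^{m-1,m}$ and use \eqref{Perron}. This gives
\begin{equation}\label{tailI}
\lim_{M\to\infty}\limsup_{x\to\infty}L^{-q^2\alpha}\,\ex|S-S_M|^{2q}=0 .
\end{equation}
Fix $M$ and substitute $t=\tau/L$. By Lemma \ref{Tilt}(b),(d), under $\pr_{2q}$ the variable $S_M/F_N^*(0)$ has bounded moments and converges in law to the product of $F_{k_0}(0)$ and an independent copy of
\[
\mathbf S_M=\frac12+\frac1{2\pi i}\,\mathrm{p.v.}\!\int\mathbf F_{2q}(\tau)e^{i\tau}\chi(e^{-M}\tau)\frac{d\tau}\tau .
\]
Thus $\ex|S_M|^{2q}/\ex|F_N(0)|^{2q}\to\ex|\mathbf S_M|^{2q}$. By \eqref{tailI} these limits form a Cauchy sequence in $M$, and the theorem follows with
\[
\gamma(q,\alpha)=e^{\gamma_0q^2\alpha}\lim_{M\to\infty}\ex|\mathbf S_M|^{2q}.
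\]
This constant is positive, because $\Psi_{2q,d_\beta}(x)\gg L^{q^2\alpha}$ for every $q>0$ by \cite[Theorem 1]{BHS}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Uniform}]
Put $s=(1-\alpha)/2$. The upper bounds above use only \eqref{M0}, and they give $\Psi_{2q,g}(x)\ll L^{q^2\alpha}$ uniformly for $s/2\le q\le1/2$. So let $q<s/2$ and $b=2q-s$. By \eqref{factor}, Lemma \ref{Tilt} and H\"older's inequality,
\begin{align*}
\ex V_m^s|F_N^*(0)|^b&\ll L^{q^2\alpha}\big(\ex(V_m^\sharp)^2\big)^{s/2}\big(\ex|F_{N-m_*,N}(0)|^{2b}\big)^{1/2}\\
&\ll L^{q^2\alpha}e^{-s^2m+\alpha s^2m/2},
\end{align*}
which is summable over $m$. We also have $\ex(|S_0|^s+|S-S_{M_1}|^s)|F_N^*(0)|^b\ll L^{q^2\alpha}$, by Lemma \ref{Tilt} and \eqref{Perron}. Proposition \ref{Reduce} therefore gives $\ex_{2q}|S/F_N^*(0)|^s\le C$, uniformly in $q$. By Jensen's inequality,
\[
\Psi_{2q,g}(x)=\ex|F_N^*(0)|^{2q}\cdot\ex_{2q}|S/F_N^*(0)|^{2q}\le L^{q^2\alpha}e^{O(q)}C^{2q/s}.
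\]

For the lower bound we use \cite[Theorem 2]{BHS}, which gives, for $0<q\le1$,
\[
\Psi_{2q,g}(x)^{1/q}\ge\sum_{\substack{n\le x\\ n\text{ squarefree}}}q^{\Omega(n)}\frac{|g(n)|^2}n .
\]
The same summand, summed over all squarefree $x^c$-smooth $n$, gives $\prod_{p\le x^c}(1+q|g(p)|^2/p)\gg L^{q\alpha}$. If $c$ is small, the average of $\log n$ with these weights is at most $L/2$. So the terms $n\le x$ carry at least half of the total, and $\Psi_{2q,g}(x)^{1/q}\gg L^{q\alpha}$ uniformly in $q$.
\end{proof}

\section{Oscillatory integrals of a Gaussian field}

Fix $\beta>1$ and a large integer $r$. Put
\begin{gather*}
\lambda=\max(1,\beta/2),\qquad\kappa=2\lambda/\beta,\qquad\lambda_0=(4\beta+1)/5,\\
\mu_m=2m-\tfrac32\log m,\qquad\sigma_m=e^{\beta\mu_m/2-m}=e^{(\beta-1)m}m^{-3\beta/4}.
\end{gather*}
Thus $\lambda<\lambda_0<\beta$. Let also $\omega_m=e^mm^{-1/2}$ if $\beta=2$, and $\omega_m=e^{\alpha m/4}$ if $\beta>2$. For real $m\ge1$ we consider the independent fields
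\[
G(\tau):=G_{-m,0}(\tau),\qquad\xi(\tau):=e^{ie^r\tau}\big(e^{\beta G_{0,r}(\tau)}-1\big).
\]
They will model the medium and the largest primes, in the variable $\tau=e^{-r}Lt$.

Let $f(u)=\one_{[1,e^r]}(u)/u$. The component of $\xi$ in the $j$-th Wiener chaos has spectral density $\alpha^jf^{*j}(e^r-v)/j!\le\alpha^jr^{j-1}/j!$ at the frequency $v$. We apply Gaussian hypercontractivity to each component for an upper bound, and keep only $j=1,2$ for a lower bound. This shows that for compactly supported $h\in L^2$, the centred variable $\int h\xi$ satisfies
\begin{equation}\label{xi}
\ex\Big|\int h\xi\Big|^4\ll_r\|h\|_2^4,\qquad\ex\Big(\re\int h\xi\Big)^2\gg_r\int_{|v|\le e^r-2}|\widehat h(v)|^2dv .
\end{equation}

Let $U$ be a finite union of non-overlapping intervals, each of length at least $e^m$. A \emph{profile} on $U$ is a pair of functions $y\ge0$ and $z\in\mathbb C$, of class $C^1$ on each of these intervals, with $\mu_m+y\le2\lambda_0m$. To a profile we attach
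\begin{gather*}
Q=\exp\big(\beta G-\tfrac\beta2(\mu_m+y)\big),\qquad\cI=\int_UzQ\xi\,d\tau,\\
\fp=\frac{1+y}{m^{3/2}}e^{-(\mu_m+y)^2/4m}=(1+y)e^{-m-y-(y-\frac32\log m)^2/4m},\\
\fM=\int_U\fp\,(1+e^m|y'|)\,d\tau .
\end{gather*}
Roughly speaking, $\fp$ is the density of the peaks at which $|Q|\gg1$.

In this section the indices $j,l$ run through $0,1,\dots,\lfloor m\rfloor-1,m$, and $l^-$ is the predecessor of $l$. We split $G$ into the independent layers $G_l=G_{-l,-l^-}$, $l>0$. Then $Y_l=2\re G_l$ has variance $2(l-l^-)$. Put
\[
D_j(\tau)=y(\tau)+\Big(1-\frac jm\Big)\mu_m-\sum_{l>j}Y_l(\tau),\qquad d_j=\min(j,m-j)^{1/10}.
\]
We have $|Q|^2=e^{-\beta D_0}$. Given $D_0(\tau)$, the sequence $D_j(\tau)$ is a Brownian bridge from $D_0(\tau)$ to $y(\tau)$, sampled at the times $2j$. For $K\ge1$ let $\cW_K(\tau)$ be the event that $D_j(\tau)\ge-K-d_j$ for all $j$.

\begin{lemma}\label{First}
For every profile the following hold.
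\begin{enumerate}[\upshape(a)]
\item The probability that $\cW_K(\tau)$ fails for some $\tau\in U$ is $O(e^{-K/3}\fM)$.
\item If $a\ge-K$, $c_l\ge0$ and $\sum c_l\le1/20$, then at each point of $U$
\[
\ex\big[e^{\sum c_lY_l^2};\ \cW_K,\ a\le D_0\le a+1\big]\ll_K(1+|a|)e^{\lambda_0a}\,\fp .
\]
\item For $H\ge-K$ we have $\ex\int_U|Q|^2\one_{\cW_K,\,D_0\ge H}\ll_Ke^{-cH}\fM$. Moreover $\ex\min(1,\|Q\|_2^2)\ll\fM$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $j<m$ be the largest index at which the barrier is crossed somewhere on $U$. On an interval $I$ of length at least $e^m$, every $\phi\ge0$ satisfies $\sup_I\phi\le\int_I(e^{-m}\phi+|\phi'|)$. Applying this to a ramp function of $D_j$, we get
\[
1\le\int_U(e^{-m}+|D_j'|)\,\one\{D_j\le1-K-d_j,\ D_l\ge-K-d_l\text{ for }l>j\}\,d\tau .
\]
By stationarity $D_j'(\tau)$ is independent of all the $Y_l(\tau)$, and $\ex(e^{-m}+|D_j'|)\ll e^{-j}(1+e^m|y'|)$.

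Condition on $D_j=-a$, where $a\ge K-1+d_j$. Since $d_l\le d_j+\min(l-j,m-l)^{1/10}$, Lemma \ref{Ballot} shows that the constraints for $l>j$ have probability $\ll(1+y+a)/(m-j)$. The density of $D_j$ at $-a$ is
\[
\ll(m-j)^{-1/2}\exp\Big(-\frac{((1-j/m)\mu_m+y+a)^2}{4(m-j)}\Big).
\]
Expanding the square, the exponent is at most $-(\mu_m+y)^2/4m+j\mu_m^2/4m^2-a/2$. Finally
\begin{equation}\label{three}
e^{j\mu_m^2/4m^2}\asymp e^jm^{-3j/2m},\qquad\text{and}\qquad m^{u/m}\ll u\quad(1\le u\le m).
\end{equation}
Taking $u=m-j$, we find that the index $j$ contributes $\ll\fM\int_{K-1+d_j}^\infty(1+a)e^{-a/2}da$. Summing over $j$ gives (a).

(b) Up to a bounded factor, the weight turns the $Y_l$ into independent centred Gaussians with variances in $[2,7]$, whose partial sums have variances $2j+O(1)$. The density of $D_0$ on $[a,a+1]$ is then $\ll_Km^{-1/2}e^{-(\mu_m+y)^2/4m}e^{\lambda_0a}$. Given $D_0$, the $D_j$ differ by $O(1)$ from a sampled bridge. So $\cW_K$ has conditional probability $\ll_K(1+|a|)(1+y)/m$ by Lemma \ref{Ballot}.

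(c) Sum (b) against $e^{-\beta a}$, and for the second claim combine this with (a).
\end{proof}

Let $J_m=e^{-m}(\int_0^{e^m}|e^{\beta G}|^2d\tau)^{1/2}$. We apply Lemma \ref{First}(c) with constant $y$ when $\mu_m+y\le2\lambda_0m$, and Markov's inequality with $\ex J_m^2=e^{(\alpha-1)m}$ for larger $y$. As $\lambda_0>(\beta+1)/2$, this gives
\begin{equation}\label{Jtail}
\pr(J_m>\sigma_me^{\beta y/2})\ll(1+y)e^{-y}\big(e^{-y^2/5m}+e^{-cy}\big)\qquad(y\ge0).
\end{equation}
Consequently
\begin{equation}\label{Jmom}
\ex J_m^s\ll_s\sigma_m^s\quad(0<s<2/\beta),\qquad\ex J_m\ll\omega_m\quad(\beta\ge2).
\end{equation}
For $\beta>2$ the last bound follows instead by cutting $[0,e^m]$ into unit intervals.

We call a sequence of profiles \emph{admissible} if $m\to\infty$, the functions $z$ are uniformly bounded, and, uniformly on $U$,
\[
y\to\infty,\qquad\frac{\mu_m+y}{2m}\to\lambda,\qquad y'\to0,\qquad z'\to0 .
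\]
Since the next two results concern arbitrary sequences, they hold uniformly over any family of profiles that satisfies their hypotheses uniformly.

\begin{proposition}\label{OnePeak}
If $r$ is large in terms of $\alpha$, there is a constant $c_r=c_r(\alpha)>0$ such that every admissible sequence with $\int_U\fp\to0$ satisfies
\[
1-\ex e^{i\re\cI}=c_r\int_U|z|^\kappa\fp\,d\tau+o(\fM).
\]
\end{proposition}

\begin{proof}
We use large parameters $K,H,\ell$, chosen in this order and fixed as $m\to\infty$. We write $\eps_\ell$ for quantities that tend to $0$ as $\ell\to\infty$ with $K,H$ fixed. At each point $\tau$ define the events
\[
\cR_\ell=\{D_j\ge\ell^{1/10}+d_j\text{ for all }j\ge\ell\},\qquad\cG=\cW_K\cap\{D_0\le H\}\cap\cR_\ell,
\]
and the measure $\Q=\fp^{-1}\pr(\,\cdot\cap\cW_K\cap\{D_0\le H\})$. By Lemma \ref{First}(b), $\Q[1+Y_l^2]\ll_{K,H}1$ for all $l$.

\emph{Step 1: one point.} We claim that, uniformly in $\tau$,
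\begin{equation}\label{repel}
\Q(\cR_\ell^c)\le\eps_\ell+o(1),
\end{equation}
and that under $\Q$ the finite-dimensional laws of $(D_0,Y_1,Y_2,\dots)$ converge to absolutely continuous limits depending only on $K,H,\lambda$.

The density of $D_0$ at $a\in[-K,H]$ is $\sim(2\sqrt\pi)^{-1}e^{\lambda a}\fp\,m/y$. Given $D_0=a$, the Gaussian vector $(Y_1,\dots,Y_\ell)$ converges to one with independent entries of mean $2\lambda$ and variance $2$. Condition also on this vector, and write $b=D_\ell$. For $j\ge\ell$, the barriers in $\cW_K$ and in $\cR_\ell$ are both at most $2\ell^{1/10}+\min(j-\ell,m-j)^{1/10}$ in absolute value. If $b\ge\ell^{1/7}$, Lemma \ref{Ballot} shows that each of them is respected for all $j\ge\ell$ with probability
\[
(1+\eps_\ell+o(1))(1-e^{-by/m}).
\]
Since $y/m\to2\lambda-2$, the quantity $\frac my(1-e^{-by/m})$ converges, and it is at most $b$. By the same lemma, the values $|b|\le\ell^{1/7}$ have $\Q$-measure $\ll_{K,H}\ell^{1/7}\cdot\ell^{1/7-1/2}$. The values $b<-\ell^{1/7}$ are excluded by $\cW_K$.

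This proves \eqref{repel}. It also shows that the law of $(D_0,Y_1,\dots,Y_\ell)$ under $\Q$ is within $\eps_\ell+o(1)$, in total variation, of a fixed absolutely continuous measure. Letting $\ell\to\infty$ gives the convergence.

\emph{Step 2: two points.} Let $R=100e^\ell$. We claim that
\begin{equation}\label{two}
\iint_{|\tau-\tau'|\ge R}\pr(\cG(\tau)\cap\cG(\tau'))\,d\tau\,d\tau'\le(\eps_\ell+o(1))\fM .
\end{equation}
Suppose that $|\tau-\tau'|\ge100e^j$. For $l\le j$ the correlation of $Y_l(\tau)$ and $Y_l(\tau')$ is at most $c_l:=e^{l-j}/50$ in absolute value. Their joint density is therefore at most the product of their densities times $(1-c_l^2)^{-1/2}\exp(c_lY_l(\tau)^2+c_lY_l(\tau')^2)$. If $j=m$, Lemma \ref{First}(b) bounds the integrand in \eqref{two} by $O_{K,H}(\fp(\tau)\fp(\tau'))$. These pairs contribute $O_{K,H}((\int\fp)^2)=o(\fM)$.

If $\ell\le j<m$, we keep only the following consequences of $\cG(\tau')$, which involve just the layers $l\le j$:
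\[
D_l-D_0\ge-K-H-d_l\quad(l\le j),\qquad b:=D_j-D_0\ge\ell^{1/10}+d_j-H .
\]
We absorb the weights as in Lemma \ref{First}(b). Then $b$ has density $\ll j^{-1/2}\exp(-j\mu_m^2/4m^2-b/2)$ in this range, and given $b$ the barrier has probability $\ll_{K,H}(1+b)^2/j$. By \eqref{three} with $u=j$, the integrand in \eqref{two} is
\[
\ll_{K,H}\fp(\tau)\,e^{-j}\exp\big(-(\ell^{1/10}+d_j)/3\big).
\]
We use this for $100e^j\le|\tau-\tau'|\le100e^{j+2}$ and sum over $j$. This proves \eqref{two}.

\emph{Step 3: truncation.} Fix $\eps>0$. Put $\Phi=\re(zQ\xi)\one_\cG$, $I_1=\int_U\Phi$ and $I_2=\int_U\re(zQ\xi)\one_{\cW_K\setminus\cG}$. Outside an event of probability $O(e^{-K/3}\fM)$ we have $\re\cI=I_1+I_2$. As $I_2$ is centred, the identity $e^{i(I_1+I_2)}-e^{iI_1}=(e^{iI_2}-1)+(e^{iI_1}-1)(e^{iI_2}-1)$ gives
\[
|\ex e^{i(I_1+I_2)}-\ex e^{iI_1}|\le\ex I_2^2+(\ex I_1^2\,\ex I_2^2)^{1/2}.
\]
By \eqref{xi}, Lemma \ref{First}(c) and \eqref{repel}, we have $\ex I_1^2\ll_K\fM$ and $\ex I_2^2\ll_K(e^{-cH}+\eps_\ell+o(1))\fM$. So for suitable $K,H,\ell$, replacing $\re\cI$ by $I_1$ costs at most $(\eps+o(1))\fM$. Next,
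\[
1-e^{iI_1}=-i\int_U\Phi(\tau)\exp\Big(i\int_{U\cap(-\infty,\tau)}\Phi\Big)d\tau .
\]
Since $\Phi\ll_K|\xi|\one_\cG$, by \eqref{two} we may restrict the inner integral to $[\tau-R,\tau]$ if $\ell$ is large. The points within $R$ of an endpoint of one of the intervals $I$ forming $U$ are negligible, because $\sum_I\sup_I\fp\ll e^{-m}\fM$. Thus, up to an error of at most $(2\eps+o(1))\fM$,
\begin{equation}\label{local}
1-\ex e^{i\re\cI}\approx\int_U\fp(\tau)\,\Q\Big[-i\Phi(\tau)\exp\Big(i\int_{-R}^0\Phi(\tau+s)\,ds\Big)\Big]d\tau .
\end{equation}

\emph{Step 4: the local limit.} The measure $\Q$ alters only the law of the numbers $Y_l(\tau)$. Given these, the layers are independent Gaussian fields, and $\sup_{|s|\le R}|G_l(\tau+s)-G_l(\tau)|$ has conditional mean $\ll_Re^{-l}(1+|Y_l(\tau)|)$. So the layers $l>\ell'$ contribute $O(e^{-\ell'})$, in $\Q$-mean, to the increments of $G$ on $[\tau-R,\tau]$. Together with \eqref{repel} for a large $\ell'$, this shows that the constraints with $j\ge\ell'$ in the events $\cG(\tau+s)$, $|s|\le R$, all hold outside a set of arbitrarily small $\Q$-measure.

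By Step 1, the functions $G(\tau+s)-G(\tau)$, $\xi(\tau+s)$ and $D_j(\tau+s)$, $j<\ell'$, converge jointly in law, apart from the deterministic phase $e^{ie^r\tau}$ in $\xi$. For each $s$ and $j$ the limit of $D_j(\tau+s)$ has no atoms, so the indicator functions cause no difficulty. The phase $e^{i\beta\im G(\tau)}$ becomes uniform and independent of all these functions. Indeed, $\sum_{l>\ell'}\im G_l(\tau)$ is a Gaussian of unbounded variance, independent of $\xi$, of all the $Y_l(\tau)$, and of the first $\ell'$ layers.

As $y$ and $z$ are asymptotically constant on $[\tau-R,\tau]$, and $\Phi(\tau)\ll_K|\xi(\tau)|$, the $\Q$-expectation in \eqref{local} equals $\psi_\eps(|z(\tau)|)+o(1)$, uniformly in $\tau$. The function $\psi_\eps$ depends on the sequence only through the bound for $|z|$.

Now take $U=[0,e^m]$ with $y$ and $z$ constant. Since $\eps$ is arbitrary, $(1-\ex e^{i\re\cI})/\fM$ tends to a limit $\psi(|z|)$, and $|\psi-\psi_\eps|\le2\eps$. Hence the proposition holds in general with $\psi(|z|)$ in place of $c_r|z|^\kappa$. Changing the sign of $z$ shows that $\psi$ is real. Replacing $(y,z)$ by $(y+a,ze^{\beta a/2})$ leaves $\cI$ unchanged and multiplies $\fp$ by $e^{-\lambda a}+o(1)$. It follows that $\psi(|z|)=c_r|z|^\kappa$ with $c_r\ge0$.

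\emph{Step 5: positivity.} Take $U=[0,e^m]$, $y$ constant, and $z(\tau)=z_0(e^{-m}\tau)$, where $z_0\in C_c^\infty(0,1)$ equals $1$ on $[1/3,2/3]$. Let $K=H=1$. A bridge from $a\in[1/2,1]$ to $y$ stays positive with probability $1-e^{-ay/m}\gg y/m$. So $\Q$ has mass $\gg1$, and $\pr(\cG)\gg\fp$ for large fixed $\ell$. By \eqref{two} and the second moment method, with probability $\gg\fM$ the event $\cG(\tau)$ occurs at some point where $z=1$. In that case $\sup|zQ|\gg1$.

We have $Q'=\beta G'Q$ and $\ex[|G'(\tau)|^2\mid(Y_l(\tau))_l]\ll1+\sum_le^{-l}Y_l(\tau)^2$. So Lemma \ref{First}(a),(b) shows that, for any $K'\ge1$,
\[
\pr\big(\|zQ\|_2+\|(zQ)'\|_2>M\big)\le(Ce^{-K'/3}+C_{K'}M^{-2})\fM .
\]
Choose $K'$ and then $M$ large, and recall that $\sup|h|^2\le2\|h\|_2\|h'\|_2$. We obtain an event of probability $\gg\fM$, depending only on $G$, on which $\|zQ\|_2\asymp1$ and $\|(zQ)'\|_2\ll1$. These constants do not depend on $r$. For large $r$, \eqref{xi} shows that on this event $\re\cI$ has conditional variance $\gg_r1$ and conditional fourth moment $\ll_r1$. Hence $1-\ex\cos(\eta\re\cI)\gg_r\fM$ for a small fixed $\eta$, and so $c_r>0$.
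\end{proof}

Distant peaks are almost independent, and this leads to a stable law.

\begin{proposition}\label{Stable}
Consider an admissible sequence with $\fM\ll1$, in which $U$ consists of a bounded number of intervals of length $\asymp e^{m+b}$. Suppose that $b\to\infty$, $b\ll m$, and $y\ge\frac54\log b$ on $U$. Then
\[
\ex e^{i\re\cI}=\exp\Big(-c_r\int_U|z|^\kappa\fp\,d\tau\Big)+o(1).
\]
\end{proposition}

\begin{proof}
Put $\Lambda=e^mb^{11/10}$, and cut $U$ into consecutively numbered cells of length between $\Lambda$ and $2\Lambda$. Remove the residue class of cells modulo $\lceil b^{1/10}\rceil$ that contributes least to $\fM$. By Lemma \ref{First}(c) and \eqref{xi}, this changes $\cI$ by $o(1)$ in probability. The remaining cells form blocks $I$ at mutual distance at least $\Lambda$, and $\int_I\fp\ll b^{6/5}\sup(1+y)e^{-y}=o(1)$.

Write $G_l=\mathsf k_l*\widehat W$, where the white noise $\widehat W$ is the Fourier transform of $dW$. Integration by parts gives $\mathsf k_l(s)\ll e^{l/2}/|s|$ and $\mathsf k_l'(s)\ll e^{-l/2}/|s|$. Represent $G_{0,r}$ in the same way, using an independent white noise. For each block $I$, keep both noises within distance $\Lambda/2$ of the convex hull of $I$, and resample them elsewhere. This yields independent copies $(G^I,\xi^I)$ of $(G,\xi)$.

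On $I$, the field $G_l-G_l^I$ has variance $O(e^l/\Lambda)$ and its derivative has variance $O(e^{-l}/\Lambda)$. Covering the blocks by $O(e^{m+b-l})$ intervals of length at most $e^l$, we get
\[
\ex\max_I\sup_I|G-G^I|\ll\sum_l\big(e^l(m+b-l)/\Lambda\big)^{1/2}\ll b^{-1/20}.
\]
By Lemma \ref{First}, $\|Q\|_2$ is tight. So by \eqref{xi} we may replace $G$ by $G^I$ on each block.

In the same way $\max_I\sup_I|\xi-\xi^I|\le e^{-m/2+o(m)}$ with probability $1-o(1)$. On the other hand $\ex|Q|=\fp\exp(m(\lambda-\beta/2)^2+o(m))\ll\fp\,e^{m/4}$. So we may also replace $\xi$ by $\xi^I$.

The characteristic function now factors over the blocks. By Proposition \ref{OnePeak}, the factor of $I$ is $\exp(-c_r\int_I|z|^\kappa\fp)+o(\fM_I)$, where $\fM_I$ is the contribution of $I$ to $\fM$. The errors add up to $o(1)$.
\end{proof}

In the original variable $t$, we put
\[
\xi_n(t):=e^{ie^{n+r}t}\big(e^{\beta G_{n,n+r}(t)}-1\big),\qquad\cI_n(h):=\frac1{\sigma_n}\int h(t)e^{\beta G_{0,n}(t)}\xi_n(t)\,dt .
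\]
Let $Z_k=2\re G_{0,k}$ and $d\nu_k=(2k-Z_k(t))_+e^{Z_k(t)-k}dt$.

\begin{proposition}\label{Chaos}
Let $1<\beta<2$. As the integer $k$ tends to infinity, $\nu_k$ converges vaguely in probability to a stationary random measure $\nu$, which is not almost surely zero. Let $h$ be $\cF_j$-measurable for a fixed $j$, of class $C^1$ on each of finitely many fixed compact intervals, and zero elsewhere. Then
\[
\lim_{n\to\infty}\ex e^{i\re\cI_n(h)}=\ex\exp\Big(-c_r\int|h|^\kappa d\nu\Big).
\]
\end{proposition}

\begin{proof}
Condition on $\cF_k$, and put $m=n-k$ and $\tau=e^nt$. Then $\cI_n(h)$ is the integral $\cI$ for the profile $y=\mu_n-\mu_m-Z_k$, $z=he^{i\beta\im G_{0,k}}$. As $n\to\infty$ we have $y\to2k-Z_k$, and $\fp\,d\tau\sim(1+y)e^{Z_k-k}dt$ where $y>0$.

Apply Lemma \ref{First}(a) to the field $G_{0,k}$, with depth $k$ and $y=0$. Outside an event of probability $O(e^{-K/3})$, the corresponding barrier holds on the whole support of $h$. In particular $2k-Z_k\ge\frac32\log k-K$ there. By Lemma \ref{Ballot} and the independence of $Z_k'(t)$, the expectation on this event of
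\[
\int(1+2k-Z_k)e^{Z_k-k}(1+e^{-k}|Z_k'|)\,dt
\]
is $\ll_K\int_0^\infty(1+a)^2k^{-3/2}e^{-a^2/4k}da\ll1$ for large $k$. Hence $\fM$ and $\nu_k$ are tight, and Proposition \ref{Stable} applies with $b=k$. We deduce that
\begin{equation}\label{double}
\lim_{k\to\infty}\limsup_{n\to\infty}\Big\|\ex[e^{i\re\cI_n(h)}\mid\cF_k]-\exp\Big(-c_r\int|h|^\kappa d\nu_k\Big)\Big\|_2=0 .
\end{equation}

Let $\Xi$ be a weak limit point of $e^{i\re\cI_n(h)}$ in $L^2$. By \eqref{double}, $\exp(-c_r\int|h|^\kappa d\nu_k)$ differs by $o(1)$ in $L^2$ from the convergent martingale $\ex[\Xi\mid\cF_k]$. Taking step functions $h$, we see that $\nu_k$ converges in probability to some $\nu$. Being stationary, $\nu$ almost surely gives no mass to any given point. So \eqref{double} gives the stated limit.

If $\nu$ were zero, then $\cI_n(\one_{[0,1]})$ would tend to $0$ in probability. This contradicts Proposition \ref{OnePeak} for a constant $y$ tending to infinity slowly enough.
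\end{proof}

By \eqref{xi} and \eqref{Jmom}, $\cI_n(h)/\sup|h|$ is tight whenever $h$ is supported in a fixed interval and $(h,G_{0,n})$ is independent of $\xi_n$. We may therefore approximate $h$ uniformly when applying Proposition \ref{Chaos}.

\section{At and below the critical exponent: Proof of Theorem \ref{Main}(ii),(iii)}

In this section we assume \eqref{M2}, $\beta>1$ and $0<q\le q_c$. In particular $2q\le1$, so $|\cdot|^{2q}$ is subadditive.

\subsection{Reduction to the main range of $t$}
By Lemma \ref{Compare} and \eqref{cov}, for $m\le N$ the moments of $V_m^\sharp$ are bounded by those of $J_m$, up to constants. So \eqref{factor} and \eqref{Jmom} give
\begin{equation}\label{Vm}
\ex V_m^s\ll e^{\alpha s^2(N-m)/4}\sigma_m^s\qquad(1\le m\le N,\ s<2/\beta).
\end{equation}
If $\beta<2$, we cut $U_m$ into unit intervals and use subadditivity with an exponent in $(1,2/\beta)$. This gives
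\begin{equation}\label{Vlarge}
\ex V_m^{2q}\ll\sigma_N^{2q}e^{-c(m-N)}\qquad(m>N).
\end{equation}
If $\beta<2$ and $q=q_c$, the bound \eqref{Vm} with $s=2q$ equals $L^{q^2\alpha}m^{3/\beta-3}$. For $\beta>3/2$ this is summable, so \eqref{tailI} holds and the proof in Section \ref{SecAbove} applies unchanged. This proves (ii) for $3/2<\beta<2$.

We exclude this case from now on, so that $L^{q^2\alpha}=o(\Upsilon)$. Let $U^*=\{e^r/L\le|t|\le T/e\}$. For large $K$, let $U^K$ be the part of $U^*$ given by
\[
\begin{array}{ll}
|\log|t||\le K&\text{if }q<q_c,\ \beta<2,\\
|t|\le1&\text{if }q=q_c,\ \beta\le3/2,\\
\sqrt N/K\le\log|t|\le K\sqrt N&\text{if }q<1/2,\ \beta=2,\\
|\log|t|-(\alpha/4-1)N|\le K\sqrt N&\text{if }q<1/2,\ \beta>2,\\
N/K\le\log(L|t|)\le(\alpha/4-1/K)N&\text{if }q=1/2,\ \beta\ge2.
\end{array}
\]

\begin{lemma}\label{Range}
We have $\sum_{m\le N}\ex V_m^{2q}+\ex V(\{e^{-2}\le|t|\le T\})^{2q}\ll\Upsilon$, and
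\[
\lim_{K\to\infty}\limsup_{x\to\infty}\Upsilon^{-1}\ex V(U^*\setminus U^K)^{2q}=0 .
\]
\end{lemma}

\begin{proof}
For $\beta<2$, sum \eqref{Vm} and \eqref{Vlarge} over $m$.

Let $\beta\ge2$ and $q=1/2$. Then $\ex V_m\ll L^{\alpha/4}$ by \eqref{basic}. For $\beta=2$, \eqref{Jmom} and subadditivity improve this to $L/\sqrt{m_*}$. The terms with $m>(\alpha/4+1/K)N$ are negligible, by \eqref{sharp} with $s'$ slightly larger than $1$. Both claims follow.

Let $\beta\ge2$ and $q<1/2$. The terms with $m\le N+O(1)$ contribute $o(\Upsilon)$. For $\beta=2$ this follows from \eqref{Vm}, and for $\beta>2$ from \eqref{basic} with $\max(2q,4/\alpha)<s'<1$. Put $\mathcal Y=(L^{-1}\int_0^1|F_N^*|^2dt)^{1/2}$. For $R\ge1$ and $0\le\eta\le1/2$ we have
\[
\sum_{l\ge R}\min(1,a^2/l^2)\ll a^{1+\eta}R^{-\eta},\qquad\sum_{l\le R}\min(1,a^2/l^2)\ll a^{1-\eta}R^\eta .
\]
Cutting into unit intervals and using stationarity, we deduce that
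\begin{align*}
\pr\big(V(\{|t|\ge R\})>u\omega_N\big)&\ll u^{-1-\eta}R^{-\eta}\,\ex(\mathcal Y/\omega_N)^{1+\eta},\\
\pr\big(V(\{1\le|t|\le R\})>u\omega_N\big)&\ll u^{-1+\eta}R^{\eta}\,\ex(\mathcal Y/\omega_N)^{1-\eta}.
\end{align*}
As $\Upsilon=\omega_N^{2q}$ and $\ex\mathcal Y\ll\omega_N$, the case $\eta=0$ gives the first claim. For the second, take $R$ to be the upper and the lower endpoint of $U^K$ respectively.

If $\beta>2$, take $\eta=N^{-1/2}$ and use $\ex\mathcal Y^s\ll L^{1-s+\alpha s^2/4}$. Both bounds become $O(u^{-1\mp\eta}e^{-K})$. If $\beta=2$, then \eqref{Jtail} and Lemma \ref{Compare} give, for small $\eta$,
\[
\ex(\mathcal Y/\omega_N)^{1\pm\eta}\ll N^{-1\mp\eta}\int_0^\infty(1+y)e^{\pm\eta y-y^2/5N}dy.
\]
Take $\eta=N^{-1/2}$ in the first bound and $\eta=KN^{-1/2}$ in the second. They become $O(u^{-1-\eta}e^{-K})$ and $O(u^{-1+\eta}K^{-2})$.
\end{proof}

Put $n=N-r$, and for $U\subset U^*$ define
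\[
S^{(r)}(U):=\frac1{2\pi i}\int_U\big(F_N(t)-F_n(t)\big)x^{it}\frac{dt}t .
\]
By Lemmas \ref{Cond} and \ref{Compare},
\begin{equation}\label{SV}
\ex|S^{(r)}(U)|^s\ll_r\ex V(U)^s .
\end{equation}
The same argument shows that $S^{(r)}(U^*)$ differs from $\Delta_N^{r,M_1}-\Delta_n^{r,M_1}$ by a variable whose $2q$-th moment is $O_r(L^{q^2\alpha})$. The same is true of $S-\Delta_N^{r,M_1}$. Now split $\Delta_n^{r,M_1}$ into the pieces $\Delta_n^{m-1,m}$ with $r<m\le N$, and $\Delta_n^{\lfloor N\rfloor,M_1}$. Proposition \ref{Reduce} and Lemma \ref{Range} give
\begin{equation}\label{approx}
\big|\Psi_{2q,g}(x)-\ex|S^{(r)}(U^*)|^{2q}\big|\le(Ce^{-r}+o(1))\Upsilon .
\end{equation}
If each $X(p)$ with $\log p>e^n$ is replaced by $wX(p)$, then $\Delta_N^{r,M_1}$ becomes a holomorphic function of $|w|\le1$ with value $\Delta_n^{r,M_1}$ at $0$. By subharmonicity $\ex|\Delta_n^{r,M_1}|^{2q}\le\ex|\Delta_N^{r,M_1}|^{2q}$, and so
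\begin{equation}\label{lower}
\ex|S^{(r)}(U^*)|^{2q}\le2\Psi_{2q,g}(x)+o(\Upsilon).
\end{equation}

Let $\mathfrak a$ denote $a_q(g)$ in case (ii) and $b_q(g)$ in case (iii). We will prove that for each large fixed $r$,
\begin{equation}\label{goal}
\ex|S^{(r)}(U^*)|^{2q}\sim\gamma_r(q,\alpha)\,\mathfrak a\,\Upsilon,
\end{equation}
where $\gamma_r(q,\alpha)>0$, and $\gamma_r$ has the form \eqref{gammaform} in case (iii). This implies the theorem. Indeed $\gamma_r$ converges by \eqref{approx}, and its limit is positive by \eqref{lower}. By \eqref{SV} and Lemma \ref{Range}, it suffices to evaluate the moment for $U^K$ and then let $K\to\infty$.

For an integer $k$ with $(\log N)^2\le k\le n$, we may replace $S^{(r)}(U)$ by
\[
\widetilde S_k(U):=\frac1{2\pi i}\int_UF_k(t)e^{\beta G_{k,n}(t)}\xi_n(t)\frac{dt}t .
\]
Indeed, by Lemma \ref{Couple} the coupling errors are smaller than any power of $1/L$, outside an event whose probability is smaller than any power of $1/L$. Both variables have second moment $L^{O(1)}$, so $\ex|S^{(r)}(U)-\widetilde S_k(U)|\ll1/L$.

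We shall also use the moments of isotropic stable laws. If $\ex e^{i\re(wZ)}=e^{-\mathcal D|w|^\kappa}$ for all $w\in\mathbb C$, then $Z$ is a complex Gaussian whose variance is positive and $\kappa/2$-stable. Hence
\begin{equation}\label{stablemom}
\ex|Z|^{2q}=4^q\,\frac{\Gamma(1+q)\Gamma(1-2q/\kappa)}{\Gamma(1-q)}\,\mathcal D^{2q/\kappa}\qquad(2q<\kappa).
\end{equation}

\subsection{The case $q<q_c$ and $1<\beta<2$}
By Lemma \ref{Couple}, $H_k:=F_ke^{-\beta G_{0,k}}$ converges in probability, locally uniformly, to a function $H$. This limit is $F_{k_0}$ times a continuous function without zeros. We have $|F_k|^\kappa=|H_k|^\kappa e^{Z_k}$, and $2k-Z_k\to\infty$ locally uniformly in probability. So the measure $\nu_g$ exists and equals $|H|^\kappa\nu$. The zeros of $F_{k_0}$ form a countable set independent of $\nu$, and therefore $\nu_g$ is not almost surely zero.

Take $k=\lceil(\log N)^2\rceil$. Then $\widetilde S_k(U^K)=\sigma_n\cI_n(h)$ with $h(t)=\one_{U^K}(t)H_k(t)/(2\pi it)$. Approximating $H_k$ by $H_j$ with $j$ fixed, we get from Proposition \ref{Chaos} that
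\[
\ex\exp\big(i\re(wS^{(r)}(U^K)/\sigma_n)\big)\to\ex\exp\Big(-c_r\Big|\frac w{2\pi}\Big|^\kappa\int_{U^K}|t|^{-\kappa}d\nu_g\Big).
\]
Lemma \ref{Range} and \eqref{SV}, applied with a slightly larger $q$, give uniform integrability. So the $2q$-th moments converge, and their limits are bounded uniformly in $K$. Now \eqref{stablemom} and monotone convergence show that $b_q(g)$ is finite and that \eqref{goal} holds.

\subsection{The case $q=q_c$ and $1<\beta\le3/2$}
We use a telescoping argument in the spirit of Goldie \cite{Go}. Let $\Sigma_k=S^{(r)}(U^*\cap\{|t|\le e^{-k}\})$, and write
\[
\ex|\Sigma_0|^{2q}=\sum_{0\le k<n}\delta_k,\qquad\delta_k=\ex\big[|\Sigma_k|^{2q}-|\Sigma_{k+1}|^{2q}\big].
\]
By subadditivity, \eqref{SV} and \eqref{Vm}, we have $\delta_k\ll L^{q^2\alpha}(N-k)^{3/\beta-3}$. It is therefore enough to evaluate $\delta_k$ when $k\ge(\log N)^2$ and $m:=n-k\to\infty$.

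Replace $S^{(r)}$ by $\widetilde S_k$ and rescale $t$ by $e^{-k}$. The pair $(\Sigma_k,\Sigma_{k+1})$ becomes
\[
F_k^*(0)\,\sigma_m\big(\cI_m(h),\cI_m(h\one_{|t|\le1/e})\big),\qquad h(t)=\frac{F_k(e^{-k}t)}{2\pi it\,F_k^*(0)}\one_{e^{-m}\le|t|\le1},
\]
where the Gaussian fields are independent of $F_k$. We work under $\pr_{2q}$. By Lemma \ref{Tilt}, $F_k(e^{-k}t)/F_k^*(0)$ converges in law to $F_{k_0}(0)\mathbf F_{2q}(t)$, and its supremum on $[-1,1]$ has bounded moments.

As in \eqref{Vm}, the range $|t|\asymp e^{-l}$ contributes to $\cI_m(h)$ a variable whose $q$-th moment is $\ll e^{\alpha q^2l/4}(\sigma_{m-l+1}/\sigma_m)^q\ll e^{-cl}$. So a small neighbourhood of $0$ is negligible in probability, and Proposition \ref{Chaos} gives the joint limit law of the two integrals. Conditionally on the independent objects $F_{k_0}(0)$, $\mathbf F_{2q}$ and $\nu$, each limit is isotropic $\kappa$-stable. The parameters are $c_r|F_{k_0}(0)/2\pi|^\kappa\mathcal D_a$ with $a=1$ and $a=1/e$, where
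\[
\mathcal D_a=\int_{|t|\le a}|\mathbf F_{2q}(t)/t|^\kappa d\nu(t)
\]
is almost surely finite by tightness.

The difference of the $2q$-th powers of the two integrals is at most $|\cI_m(h\one_{|t|>1/e})|^{2q}$ in absolute value. This is uniformly integrable by \eqref{Jmom}, since $2q<2/\beta$. Hence, by \eqref{stablemom},
\[
\delta_k\sim C(r,\alpha)\,\ex\big[\mathcal D_1^{q\beta}-\mathcal D_{1/e}^{q\beta}\big]\,\ex|F_k(0)|^{2q}\,\sigma_m^{2q},
\]
with $C(r,\alpha)>0$. The first expectation is finite, and it is positive because $\nu$ is stationary and non-zero. Finally
\[
\ex|F_k(0)|^{2q}\sigma_m^{2q}\sim a_q(g)e^{q^2\alpha(n+\gamma_0)}m^{3/\beta-3}.
\]
Summing over $k$ gives \eqref{goal}.

\subsection{The case $q<1/2$ and $\beta\ge2$}
Now $\kappa=1$. Condition on $\cF_k$, and put $m=n-k$ and $\tau=e^nt$. For $u>0$ and $w\in\mathbb C$, the variable $w\widetilde S_k(U)/u$ is the integral $\cI$ for a pair $(y,z)$ with
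\begin{equation}\label{profile}
e^{-\beta(\mu_m+y)/2}=\frac{|F_k^*(t)|}{u|\tau|},\qquad|z|=\frac{|wF_{k_0}(t)|}{2\pi}.
\end{equation}
Put $v=(\mu_m+y-\beta m)/\sqrt m$. Completing the square, we find for $y\ge0$ that
\begin{equation}\label{density}
\fp=\frac{\omega_m|F_k^*(t)|}{u|\tau|}\cdot\frac{\varphi_m(v)}{\sqrt m},\qquad\varphi_m(v)=\frac{e^{\alpha m/4}}{\omega_m}\cdot\frac{1+y}m\,e^{-v^2/4}.
\end{equation}
Here $\varphi_m(v)\ll(1+|v|)e^{-v^2/4}$, and $\varphi_m\to\varphi$ uniformly, where $\varphi(v)=v_+e^{-v^2/4}$ if $\beta=2$ and $\varphi(v)=(\beta-2)e^{-v^2/4}$ if $\beta>2$.

Take $k=\lceil(\log N)^2\rceil$, $U=U^K$ and $u=\omega_m\ex|F_k(0)|$. Then $u\sim a_{1/2}(g)e^{\alpha(\gamma_0-r)/4}\omega_N$, and
\[
v=\frac2{\beta\sqrt m}\Big(\log|t|-\Big(\frac\alpha4-1\Big)N-\log|F_k^*(t)|+O(k)\Big).
\]
By Lemma \ref{Tilt}(c), with probability $1-o(1)$ the quantity $|\log F_k^*|+e^{-k}|(\log F_k^*)'|$ is at most $N^{2/3}$ on $U$, and at most $N^{1/3}$ if $\beta=2$. The profile is then admissible, with $y\gg_K\sqrt N$. By \eqref{density} and Lemma \ref{Tilt}(b), $\fM$ has bounded expectation on this event. So Proposition \ref{Stable} applies.

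Since $\ex|F_k^*(0)|\,\big|\log|F_k^*(0)|\big|\ll k\,\ex|F_k^*(0)|$ and $\varphi$ is Lipschitz, we may drop the term $\log|F_k^*(t)|$ from $v$ when computing $\int|z|\fp$. Lemma \ref{LLN}, applied on intervals of length $\exp(N^{1/3})$, then gives
\[
\int|z|\fp\,d\tau=\frac{|w|}{2\pi}\int_U\frac{|F_k(t)|}{\ex|F_k(0)|}\frac{\varphi_m(v)}{\sqrt m}\frac{dt}{|t|}\longrightarrow\frac{\beta|w|}{2\pi}\int_{I_K}\varphi(v)\,dv
\]
in probability. The intervals $I_K$ exhaust the set $\{\varphi>0\}$ as $K\to\infty$. Thus $S^{(r)}(U^K)/u$ converges in law to an isotropic $1$-stable variable whose parameter does not depend on $g$. Uniform integrability follows again from Lemma \ref{Range} with a larger $q$, and \eqref{stablemom} gives \eqref{goal}.

\subsection{The case $q=1/2$ and $\beta\ge2$}
Put $\eps=1/K$. For integers $j$ with $\eps N\le j\le(\alpha/4-\eps)N$, let
\[
B_j=\{e^{j-1+\eps}\le L|t|\le e^j\},\qquad\Sigma_j=S^{(r)}(B_j).
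\]
By stationarity and the bounds for $\ex V_m$ in the proof of Lemma \ref{Range}, the gaps between these sets contribute $O(\eps\Upsilon)$. We first show that the $\Sigma_j$ contribute additively, and then evaluate each of them.

We have $0\le\sum|\Sigma_j|-|\sum\Sigma_j|\le2\sum_{j<l}|\Sigma_j\Sigma_l|^{1/2}$. As for \eqref{SV},
\[
\ex|\Sigma_j\Sigma_l|^{1/2}\ll\ex\big(V(B_j)V(B_l)\big)^{1/2}.
\]
Take out the factor $\sup|F^*_{N-l_*}|$ as in \eqref{factor}. By \eqref{cov}, the covariance of the remaining field between $B_j$ and $B_l$ is $O_\eps(1)$ if $l\le N$, and $O_\eps(\log N)$ in general. By Lemma \ref{Compare} we may treat the two integrals as independent, at the cost of a factor $O_\eps(1)$ or $N^{O_\eps(1)}$ respectively.

If $\beta=2$, then $l\le N$, and \eqref{Jmom} gives
\[
\ex|\Sigma_j\Sigma_l|^{1/2}\ll_\eps e^{N-l}\sigma_l^{1/2}e^{(l-j)/4}\sigma_j^{1/2}=Le^{-(l-j)/4}(jl)^{-3/4}.
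\]
If $\beta>2$, we use the first moment for $B_j$, and \eqref{sharp} with $s'$ slightly smaller than $1$ for $B_l$. Since $\alpha l_*/4-l\gg_\eps N$, this gives the bound $L^{\alpha/4-c(\eps)}$ with $c(\eps)>0$. In both cases
\begin{equation}\label{additive}
\ex\Big|\sum_j\Sigma_j\Big|=\sum_j\ex|\Sigma_j|+o(\Upsilon).
\end{equation}

To evaluate $\ex|\Sigma_j|$, take $k=\max(\lceil N-j\rceil+2,\lceil(\log N)^2\rceil)$ and $m=n-k$. Put
\[
\mathcal A=\int_{B_j}\big(|F_k^*(t)|+e^{-k}|(F_k^*)'(t)|\big)\frac{dt}{|t|},
\]
so that $\ex\mathcal A\ll\ex|F_k(0)|$. Cutting $B_j$ into intervals of length $\asymp e^{-k}$, and using \eqref{xi} and \eqref{Jmom}, we always have $\ex[|\widetilde S_k(B_j)|\mid\cF_k]\ll\omega_m\mathcal A$.

Let $\mathcal E$ be the event that both the oscillation of $\log F_k^*$ and $e^{-k}|(\log F_k^*)'|$ are at most $N^{2/3}$ on $B_j$, with $N^{1/3}$ in place of $N^{2/3}$ if $\beta=2$. Then $\ex[\mathcal A;\mathcal E^c]=o(\ex|F_k(0)|)$. If $k=\lceil N-j\rceil+2$, which is always the case for $\beta=2$, this follows from Lemma \ref{Tilt}(b). Otherwise it follows from Lemma \ref{Tilt}(c) and Cauchy--Schwarz.

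On $\mathcal E$ we use the identity
\[
|Z|=\int_0^1\!\!\int_0^\infty\big(1-\cos\re(e^{2\pi i\vartheta}Z/u)\big)\,du\,d\vartheta
\]
with $Z=\widetilde S_k(B_j)$, and take conditional expectations using \eqref{profile}. There are three ranges of $u$.

Those $u$ for which $y<0$ somewhere satisfy $u\ll\sigma_m\mathcal A$, so they contribute $o(\omega_m\mathcal A)$.

If $\mu_m+y>2\lambda_0m$ somewhere, then $\mu_m+y\ge(2\lambda_0-o(1))m$ everywhere. We bound the integrand by $O(\ex\|Q\|_2^2)$, and these $u$ contribute $\ll e^{(\alpha-\beta\lambda_0+o(1))m}\mathcal A=o(\omega_m\mathcal A)$.

For the remaining $u$ the integrand is $O(\fM)$, by Lemma \ref{First}(c) and \eqref{xi}. At each fixed $t$ we have $du/u=\frac\beta2\sqrt m\,dv$. Moreover $v$ varies over $B_j$ by $O(N^{1/6})$, and by $O(N^{-1/6})$ if $\beta=2$. So by \eqref{density}, at a cost of $o(\omega_m\mathcal A)$ we may keep only those $u$ for which $|v|\le N^{1/4}$ throughout $B_j$, and also $v\ge N^{-1/10}$ if $\beta=2$. These profiles are admissible, and $\int\fp\,d\tau\to0$. Indeed, either the range of $\tau$ has length $O(e^m)$, or else $m\sim N$, $\fp=e^{-\alpha m/4+o(m)}$ and the length is $O(e^{(\alpha/4-\eps)N})$.

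Proposition \ref{OnePeak} and \eqref{density} now give, on $\mathcal E$,
\[
\ex\big[|\widetilde S_k(B_j)|\bigm|\cF_k\big]=\frac{c_r\beta}{4\pi}\,\omega_m\int_{\mathbb R}\varphi(v)\,dv\int_{B_j}|F_k(t)|\frac{dt}{|t|}+o(\omega_m\mathcal A).
\]
Taking expectations, we get, uniformly in $j$,
\[
\ex|\Sigma_j|\sim(1-\eps)\frac{c_r\beta}{2\pi}\Big(\int_{\mathbb R}\varphi\Big)a_{1/2}(g)e^{\alpha(n+\gamma_0)/4}\times\begin{cases}j^{-1/2}&\text{if }\beta=2,\\1&\text{if }\beta>2.\end{cases}
\]
We insert this in \eqref{additive} and let $\eps\to0$. This proves \eqref{goal} in the last case, and completes the proof of Theorem \ref{Main}. \qed

\begin{thebibliography}{99}

\bibitem{Ai} E. A\"id\'ekon, \emph{Convergence in law of the minimum of a branching random walk}, Ann. Probab. 41 (2013).

\bibitem{BH} F. Bertacco and M. Hairer, \emph{How does the supercritical GMC converge?}, arXiv:2504.06956.

\bibitem{BBSSZ} A. Bondarenko, O. F. Brevig, E. Saksman, K. Seip and J. Zhao, \emph{Pseudomoments of the Riemann zeta function}, Bull. Lond. Math. Soc. 50 (2018).

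\bibitem{BHS} A. Bondarenko, W. Heap and K. Seip, \emph{An inequality of Hardy--Littlewood type for Dirichlet polynomials}, J. Number Theory 150 (2015); arXiv:1405.6516.

\bibitem{BDZ} M. Bramson, J. Ding and O. Zeitouni, \emph{Convergence in law of the maximum of the two-dimensional discrete Gaussian free field}, Comm. Pure Appl. Math. 69 (2016).

\bibitem{CCFG} Y. Cai, B. Chen, X. Fang and F. Guo, \emph{Fourier asymptotics of critical Gaussian multiplicative chaos on the circle}, arXiv:2610.05985.

\bibitem{CG} B. Conrey and A. Gamburd, \emph{Pseudomoments of the Riemann zeta-function and pseudomagic squares}, J. Number Theory 117 (2006).

\bibitem{DRSV} B. Duplantier, R. Rhodes, S. Sheffield and V. Vargas, \emph{Critical Gaussian multiplicative chaos: convergence of the derivative martingale}, Ann. Probab. 42 (2014).

\bibitem{Ge} M. Gerspach, \emph{Low pseudomoments of the Riemann zeta function and its powers}, arXiv:1909.10224.

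\bibitem{GL} M. Gerspach and Y. Lamzouri, \emph{Low pseudomoments of Euler products}, arXiv:2103.03870.

\bibitem{Go} C. M. Goldie, \emph{Implicit renewal theory and tails of solutions of random equations}, Ann. Appl. Probab. 1 (1991).

\bibitem{GW} O. Gorodetsky and M. D. Wong, \emph{On the limiting distribution of sums of random multiplicative functions}, arXiv:2508.12956.

\bibitem{Ham} J. Hamdan, \emph{Partial sums of random multiplicative functions with supercritical divisor twists}, arXiv:2604.05563.

\bibitem{Har} A. J. Harper, \emph{Moments of random multiplicative functions, I: Low moments, better than squareroot cancellation, and critical multiplicative chaos}, Forum Math. Pi 8 (2020).

\bibitem{Ka} J.-P. Kahane, \emph{Sur le chaos multiplicatif}, Ann. Sci. Math. Qu\'ebec 9 (1985).

\bibitem{KS} I. Karatzas and S. E. Shreve, \emph{Brownian Motion and Stochastic Calculus}, second edition, Springer, 1991.

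\bibitem{MRV} T. Madaule, R. Rhodes and V. Vargas, \emph{Glassy phase and freezing of log-correlated Gaussian potentials}, Ann. Appl. Probab. 26 (2016).

\bibitem{MV} H. L. Montgomery and R. C. Vaughan, \emph{Hilbert's inequality}, J. London Math. Soc. (2) 8 (1974).

\bibitem{SW} E. Saksman and C. Webb, \emph{The Riemann zeta function and Gaussian multiplicative chaos: statistics on the critical line}, Ann. Probab. 48 (2020).

\end{thebibliography}

\end{document}
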